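\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{natbib}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{example}{Example}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\disp}{\leq_{\rm disp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An exact $\ell^1$ isoperimetric inequality for log-concave product measures, with application to the dispersion of sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we solve the isoperimetric problem for the $\ell^1$ distance under any product of symmetric log-concave distributions. Among Borel sets of given probability, the half-spaces $\{x_1+\dots+x_n\leq c\}$ have the smallest neighbourhoods. The factors need not be identical. Without symmetry, the same half-spaces are optimal among monotone sets. A lattice version extends the inequalities of Harper and of Bollob\'as and Leader for monotone sets to arbitrary log-concave weights, and a tensorization theorem covers $\ell^1$ products of spheres. We deduce optimal upper and lower bounds on all quantile differences of a function of independent log-concave variables. In particular, the dispersive order is preserved by summation as soon as one variable in each compared pair is log-concave.
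\end{abstract}

\noindent{\it Keywords}: Bounded differences; Dispersive order; Isoperimetric problem; Log-concavity; Nonlinear autoregression; Product measure.

\section{Introduction}

Functions of independent variables that are Lipschitz in each argument occur in statistics (estimators with bounded influence), operations research (waiting and passage times), combinatorics (parameters of random graphs) and time series analysis (nonlinear autoregressions). Their fluctuations are governed by an isoperimetric problem: under a product measure, which sets of given probability have the smallest neighbourhoods for the $\ell^1$ distance?

Earlier work on product measures is of three kinds. The first gives concentration inequalities \citep{mcd89,tal95,led01}, or asymptotic solutions as the dimension grows \citep{abs98}. These results are very general, but they do not identify the optimal sets for a given measure and dimension.

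The second gives exact solutions for other distances. Half-spaces are optimal for Gaussian measures and the Euclidean distance \citep{bor75,st78}, and \cite{bob96} studies their optimality for log-concave products and the supremum distance. The Gaussian theorem also settles the Gaussian $\ell^1$ problem, because an $\ell^1$ ball of radius $t$ contains a Euclidean ball of radius $t/\sqrt n$.

The third, which is the closest to the present work, gives exact $\ell^1$ solutions for particular measures. It covers counting measure on the discrete cube \citep{har66}, the lattice \citep{ww77}, the even torus \citep{bl90} and the grid \citep{bl91a}. The continuous cube follows by a limit \citep{nak19}. \cite{bl91b} also treat monotone subsets of the discrete cube when all coordinates have the same bias. To our knowledge, the problem has remained open for products of Laplace or logistic distributions, for products of spheres of dimension at least two, and for monotone subsets of the cube with unequal biases.

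In this paper, we solve all these cases by showing that log-concavity of the factors is enough. The optimal bound is given by the convolution of the one-dimensional distributions. We reduce the problem to two dimensions by replacing the sections of a set with model sets, which is a classical device \citep{bl91a,bm00,gro03}. The new ingredient is the two-dimensional inequality. We compare each piece of a monotone set that lies above the diagonal line with each piece that is missing below it. By log-concavity, a shift in one of the two coordinate directions always favours the former over the latter.

The same argument answers a question on stochastic orders. \cite{lt81} proved that adding an independent variable preserves the dispersive order if and only if this variable is log-concave. When two sums of $n$ terms are compared by exchanging one term at a time, their theorem requires log-concavity of all but two of the $2n$ variables \citep[see][Section 3.B]{ss07}. We show that one log-concave variable in each of the $n$ pairs suffices. The inequality of \cite{rog87} for the maximal density of a sum is a special case.

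Section~\ref{sec:2} sets out the definitions and the basic examples. Section~\ref{sec:3} states the isoperimetric inequalities, first for monotone sets and then for arbitrary sets. Section~\ref{sec:4} draws the consequences for dispersion, and Section~\ref{sec:5} concludes. The proofs are given in the supplement, whose items carry the prefix S.

\section{Log-concave products and their enlargements}\label{sec:2}

\subsection{Framework}

A density on $\R$ is log-concave if its logarithm, with values in $[-\infty,\infty)$, is concave. A probability mass function (pmf) $(w_j)_{j\in\Z}$ is log-concave if its support is an interval of $\Z$ and $w_j^2\geq w_{j-1}w_{j+1}$ for all $j$. In that case
\begin{equation}\label{lc}
w_{i+1}w_j\geq w_iw_{j+1},\qquad i\leq j .
\end{equation}
Both classes are closed under convolution \citep[see][]{kg71,sw14}.

Vectors are compared coordinate by coordinate. A subset $A$ of $\R^n$ or $\Z^n$ is called \emph{decreasing} if $x\leq y$ and $y\in A$ imply $x\in A$. The boundary of a decreasing subset of $\R^n$ meets each line of direction $(1,\dots,1)$ at most once. Such a set therefore differs from its interior by a Lebesgue null set. Let
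$$
\Delta_n=\{v\in[0,\infty)^n:\ v_1+\dots+v_n=1\}.
$$
For decreasing sets $A\subset\R^n$ and $D\subset\Z^n$, we consider the decreasing sets
$$
A+t\Delta_n,\quad t\in\R,\qquad\mbox{and}\qquad D^{(m)}=D+(m\Delta_n\cap\Z^n),\quad m\in\Z .
$$
For positive $t$ and $m$, they are obtained by adding the $\ell^1$ balls of radii $t$ and $m$. For negative $t$ and $m$, they are subsets of $A$ and $D$. For instance, $D^{(-1)}$ is $D$ without its maximal elements.

To deal with arbitrary sets, let $(E,d)$ be a separable metric space with a Borel probability measure $\mu$, and write $A^t=\{x:d(x,A)<t\}$. We call a continuous cumulative distribution function (cdf) $F$ an \emph{isoperimetric bound} for $(E,d,\mu)$ if
\begin{equation}\label{iso}
\mu(A)>F(c)\quad\Rightarrow\quad\mu(A^t)\geq F(c+t)
\end{equation}
for all Borel sets $A$, all $c\in\R$ and all $t>0$. The bound is \emph{attained} by $h$ if $h:E\to\R$ is $1$-Lipschitz and has cdf $F$ under $\mu$. In each of the following classical examples, the bound is attained and has a log-concave density.

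\begin{example}[Symmetric log-concave distributions]\label{ex:line}
For a log-concave density on $\R$, the minimum of $\mu(A^t)$ over the sets of given probability is reached at a left or a right half-line \citep{bob96}. If the density is symmetric, the two half-lines give the same value. The cdf of $\mu$ is then an isoperimetric bound, attained by $h(x)=x$. This includes the uniform, Laplace and logistic distributions.\qed
\end{example}

\begin{example}[Spheres]\label{ex:sphere}
On a sphere of dimension $k\geq1$ and radius $\rho$, with the geodesic distance and the uniform distribution, caps minimize $\mu(A^t)$ by the L\'evy--Schmidt theorem \citep[see][Chapter 2]{led01}. The bound is attained by the distance to a pole, whose density is proportional to $\sin^{k-1}(r/\rho)$ on $(0,\pi\rho)$.\qed
\end{example}

\begin{example}[Gaussian spaces]\label{ex:gauss}
On Euclidean $\R^k$ with the standard Gaussian measure, the standard normal cdf is an isoperimetric bound \citep{bor75,st78}. It is attained by the first coordinate.\qed
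\end{example}

\subsection{Dispersive order}

Let $Q_X(u)=\inf\{x:P(X\leq x)\geq u\}$ be the quantile function of $X$. We write $X\disp Z$ if
\begin{equation}\label{dispdef}
Q_X(u')-Q_X(u)\leq Q_Z(u')-Q_Z(u),\qquad 0<u<u'<1 .
\end{equation}
The order passes to limits in distribution, since quantile functions are left-continuous and converge at the continuity points of their limit.

It controls both tails and local probabilities. If $X\disp Z$, then
$$
P\{X>Q_X(u)+t\}\leq P\{Z>Q_Z(u)+t\},\qquad u\in(0,1),\ t\geq0,
$$
and likewise for the lower tails. If, in addition, $X$ has a density bounded by $M$, then so has $Z$.

\section{Isoperimetric inequalities}\label{sec:3}

\subsection{Decreasing sets}

We begin with the lattice, from which all the other cases will be deduced. The \emph{interpolated cdf} of an integer-valued variable $S$ is the continuous function that equals $P(S\leq k)$ at each integer $k$ and is linear between consecutive integers. It plays the role of the fractional balls of \cite{bl91b}.

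\begin{thm}\label{thm:lattice}
Let $K=(K_1,\dots,K_n)$ have independent coordinates with log-concave pmfs, and let $H$ be the interpolated cdf of $K_1+\dots+K_n$. For every decreasing set $D\subset\Z^n$, every $c\in\R$ and every $m\in\Z$,
\begin{equation}\label{main1}
P(K\in D)>H(c)\quad\Rightarrow\quad P\left(K\in D^{(m)}\right)\geq H(c+m).
\end{equation}
\end{thm}

When $0<H(c)<1$, the assumption can be weakened to $P(K\in D)\geq H(c)$, by applying \eqref{main1} at $c'<c$ and letting $c'\uparrow c$. For integer $c$, the set $D=\{k:k_1+\dots+k_n\leq c\}$ then gives equality.

\begin{example}[The cube with unequal biases]\label{ex:cube}
Let the $K_i$ be Bernoulli variables with arbitrary parameters $p_i\in(0,1)$, and let $S$ be their sum. Suppose that a decreasing subset of $\{0,1\}^n$ has probability at least $P(S\leq r)$, where $r\in\{0,\dots,n-1\}$. Theorem~\ref{thm:lattice}, applied to the decreasing subset of $\Z^n$ that it generates, shows that its Hamming neighbourhood of radius $m$ has probability at least $P(S\leq r+m)$. Thus the ordinary Hamming balls are optimal whatever the $p_i$. The case $p_1=\dots=p_n$ is due to \cite{bl91b}.\qed
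\end{example}

\begin{rem}[Link with Sperner theory]
For $m=-1$, Theorem~\ref{thm:lattice} implies that no antichain has a larger probability than the largest atom of $K_1+\dots+K_n$. This is known. It follows, as does the whole case $m<0$, from the normalized matching theorem of \cite{hk73} and \cite{har74}. The new part of Theorem~\ref{thm:lattice} is the case $m>0$, although our proof handles both signs at once.
\end{rem}

The continuous counterpart reads as follows.

\begin{thm}\label{thm:cont}
Let $Y=(Y_1,\dots,Y_n)$ have independent coordinates with log-concave densities, and let $H$ be the cdf of $Y_1+\dots+Y_n$. For every decreasing set $A\subset\R^n$ and all $c,t\in\R$,
\begin{equation}\label{main2}
P(Y\in A)>H(c)\quad\Rightarrow\quad P(Y\in A+t\Delta_n)\geq H(c+t).
\end{equation}
\end{thm}

By the next proposition, the class of admissible factors cannot be enlarged among smooth positive densities.

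\begin{prop}\label{prop:nec}
Let $Y_1$ have a positive density $f$ with a bounded continuous derivative, and let $Z$ be an independent standard normal variable. Suppose that, for every $\tau>0$, the vector $Y=(Y_1,\sqrt\tau Z)$ satisfies \eqref{main2} for all decreasing $A$, all $c$ and all $t>0$. Then $f$ is log-concave.
\end{prop}

\subsection{Arbitrary sets}

The $\ell^1$ product of the spaces $(E_i,d_i,\mu_i)$, $1\leq i\leq n$, is $E_1\times\dots\times E_n$ with the distance $\sum_id_i(x_i,y_i)$ and the measure $\mu=\mu_1\otimes\dots\otimes\mu_n$.

\begin{thm}\label{thm:tensor}
Suppose that each $(E_i,d_i,\mu_i)$ has an isoperimetric bound $F_i$ with a log-concave density.

i) The convolution $H$ of the distributions $F_1,\dots,F_n$ is an isoperimetric bound for the $\ell^1$ product.

ii) Suppose also that each $F_i$ is attained by $h_i$. Let $0<H(c)<1$ and
$$
C=\{x:\ h_1(x_1)+\dots+h_n(x_n)\leq c\}.
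$$
Then every Borel set $A$ with $\mu(A)\geq\mu(C)$ satisfies
$$
\mu(A^t)\geq\mu(C^t)=H(c+t),\qquad t>0 .
$$
\end{thm}

Part ii) solves the isoperimetric problem, for all probabilities and all radii, in any $\ell^1$ product of the spaces of Examples~\ref{ex:line}--\ref{ex:gauss}. For symmetric log-concave distributions on $\R$, the half-spaces $\{x_1+\dots+x_n\leq c\}$ are optimal. For spheres of any dimensions and radii, the metric balls are optimal. Weighted distances $\sum_ib_id_i$ with $b_i>0$ are covered by rescaling the factors.

\section{Bounds on dispersion}\label{sec:4}

\subsection{Functions of independent variables}

Let $Y$ be as in Theorem~\ref{thm:cont}. Denote by $J_i$ the interior of the support of $Y_i$, and set $J=J_1\times\dots\times J_n$.

\begin{thm}\label{thm:func}
Let $\varphi:J\to\R$, and let the $a_i$ and $b_i$ be non-negative constants.

i) If $\varphi(y')-\varphi(y)\geq\sum_ia_i(y_i'-y_i)$ whenever $y\leq y'$, then
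$$
a_1Y_1+\dots+a_nY_n\disp\varphi(Y).
$$

ii) If $0\leq\varphi(y')-\varphi(y)\leq\sum_ib_i(y_i'-y_i)$ whenever $y\leq y'$, then
\begin{equation}\label{upper}
\varphi(Y)\disp b_1Y_1+\dots+b_nY_n .
\end{equation}

iii) If the densities of the $Y_i$ are symmetric and $|\varphi(y')-\varphi(y)|\leq\sum_ib_i|y_i'-y_i|$ for all $y,y'$, then \eqref{upper} holds.
\end{thm}

Linear functions give equality in all three parts. Parts ii) and iii) are therefore exact versions, for the given distributions, of the bounded differences inequality. Part i) is an exact anti-concentration inequality.

\subsection{Sums}

\begin{thm}\label{thm:sum}
Let $X_1,\dots,X_n$ be independent, and let $Z_1,\dots,Z_n$ be independent. Suppose that for each $i$ there is a variable $Y_i$ with a log-concave density such that $X_i\disp Y_i\disp Z_i$. Then
$$
X_1+\dots+X_n\disp Z_1+\dots+Z_n .
$$
In particular, this holds if, for each $i$, $X_i\disp Z_i$ and at least one of $X_i$ and $Z_i$ has a log-concave density.
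\end{thm}

\begin{rem}[No pair can be exempted]
Let $B$ be Bernoulli with parameter $1/2$, and let $U$ be independent and uniform on $(0,1)$. Then $B\disp B$ and $U/4\disp U/2$. However, the quantile function of $B+U/4$ has a jump of $3/4$ at $1/2$, whereas that of $B+U/2$ has a jump of $1/2$. The conclusion fails, although only one pair violates the assumption.
\end{rem}

\begin{rem}[Link with Rogozin's inequality]
A variable $Z_i$ has a density bounded by $M_i$ if and only if $Y_i\disp Z_i$, where $Y_i$ is uniform on $(0,1/M_i)$. Theorem~\ref{thm:sum} thus contains the result of \cite{rog87} that uniform summands maximize the density of the sum. It shows further that they minimize every difference of two quantiles. The corresponding problem for the atoms of integer-valued sums is different and is not addressed here; see \cite{kur26} for an asymptotic solution.
\end{rem}

\subsection{Nonlinear autoregressions}

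Consider the recursion
$$
X_t=g_t(X_{t-1},\dots,X_{t-p})+Y_t,\qquad 1\leq t\leq n,
$$
with fixed initial values and independent innovations $Y_t$ having log-concave densities. For $a\in[0,\infty)^p$, let $X^a_t=\sum_{j=1}^pa_jX^a_{t-j}+Y_t$ be the linear autoregression started from zero.

\begin{prop}\label{prop:ar}
Let $a,b\in[0,\infty)^p$. Suppose that, for all $t$ and all $x\leq x'$,
\begin{equation}\label{slopes}
\sum_{j=1}^pa_j(x_j'-x_j)\leq g_t(x')-g_t(x)\leq\sum_{j=1}^pb_j(x_j'-x_j).
\end{equation}
Then
$$
\sum_{t=1}^nX^a_t\ \disp\ \sum_{t=1}^nX_t\ \disp\ \sum_{t=1}^nX^b_t .
$$
For symmetric innovations, the second inequality also holds when \eqref{slopes} is replaced by $|g_t(x')-g_t(x)|\leq\sum_jb_j|x_j'-x_j|$ for all $x,x'$.
\end{prop}

For example, the threshold model $g_t(x)=\phi_1\max(x,0)+\phi_2\min(x,0)$ with $\phi_1,\phi_2\geq0$ lies between the linear models with coefficients $\min(\phi_1,\phi_2)$ and $\max(\phi_1,\phi_2)$. The comparison holds for every $n$ and requires neither stationarity nor mixing.

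\section{Conclusion}\label{sec:5}

Under $\ell^1$ products, log-concave isoperimetric bounds combine by convolution, and nothing is lost in the process. This identifies optimal sets for all products of symmetric log-concave distributions and of spheres, and optimal monotone sets for all log-concave products on $\R^n$ and $\Z^n$. It also yields exact two-sided bounds on dispersion, and the closure of the dispersive order under summation with one log-concave variable per pair.

One case is not settled here. For non-monotone sets and asymmetric densities, the better of the two half-lines in Example~\ref{ex:line} depends on the probability of the set. We do not know whether one of the half-spaces $\{\pm x_1\pm\dots\pm x_n\leq c\}$ is then always optimal.

\begin{thebibliography}{99}

\bibitem[Alon et al.(1998)]{abs98}
Alon, N., Boppana, R. and Spencer, J. (1998). An asymptotic isoperimetric inequality. {\it Geom. Funct. Anal.} 8, 411--436.

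\bibitem[Barthe and Maurey(2000)]{bm00}
Barthe, F. and Maurey, B. (2000). Some remarks on isoperimetry of Gaussian type. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 36, 419--434.

\bibitem[Bobkov(1996)]{bob96}
Bobkov, S. (1996). Extremal properties of half-spaces for log-concave distributions. {\it Ann. Probab.} 24, 35--48.

\bibitem[Bollob\'as and Leader(1990)]{bl90}
Bollob\'as, B. and Leader, I. (1990). An isoperimetric inequality on the discrete torus. {\it SIAM J. Discrete Math.} 3, 32--37.

\bibitem[Bollob\'as and Leader(1991a)]{bl91a}
Bollob\'as, B. and Leader, I. (1991a). Compressions and isoperimetric inequalities. {\it J. Combin. Theory Ser. A} 56, 47--62.

\bibitem[Bollob\'as and Leader(1991b)]{bl91b}
Bollob\'as, B. and Leader, I. (1991b). Isoperimetric inequalities and fractional set systems. {\it J. Combin. Theory Ser. A} 56, 63--74.

\bibitem[Borell(1975)]{bor75}
Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. {\it Invent. Math.} 30, 207--216.

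\bibitem[Gromov(2003)]{gro03}
Gromov, M. (2003). Isoperimetry of waists and concentration of maps. {\it Geom. Funct. Anal.} 13, 178--215.

\bibitem[Harper(1966)]{har66}
Harper, L.H. (1966). Optimal numberings and isoperimetric problems on graphs. {\it J. Combin. Theory} 1, 385--393.

\bibitem[Harper(1974)]{har74}
Harper, L.H. (1974). The morphology of partially ordered sets. {\it J. Combin. Theory Ser. A} 17, 44--58.

\bibitem[Hsieh and Kleitman(1973)]{hk73}
Hsieh, W.N. and Kleitman, D.J. (1973). Normalized matching in direct products of partial orders. {\it Stud. Appl. Math.} 52, 285--289.

\bibitem[Keilson and Gerber(1971)]{kg71}
Keilson, J. and Gerber, H. (1971). Some results for discrete unimodality. {\it J. Amer. Statist. Assoc.} 66, 386--389.

\bibitem[Kurauskas(2026)]{kur26}
Kurauskas, V. (2026). An asymptotically optimal bound for the concentration function of a sum of independent integer random variables. arXiv:2603.11043.

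\bibitem[Ledoux(2001)]{led01}
Ledoux, M. (2001). {\it The Concentration of Measure Phenomenon}. American Mathematical Society.

\bibitem[Lewis and Thompson(1981)]{lt81}
Lewis, T. and Thompson, J.W. (1981). Dispersive distributions, and the connection between dispersivity and strong unimodality. {\it J. Appl. Probab.} 18, 76--90.

\bibitem[McDiarmid(1989)]{mcd89}
McDiarmid, C. (1989). On the method of bounded differences. In {\it Surveys in Combinatorics 1989}, 148--188. Cambridge University Press.

\bibitem[Nakajima(2019)]{nak19}
Nakajima, H. (2019). Isoperimetric inequality on a metric measure space and Lipschitz order with an additive error. arXiv preprint.

\bibitem[Rogozin(1987)]{rog87}
Rogozin, B.A. (1987). An estimate for the maximum of the convolution of bounded densities. {\it Theory Probab. Appl.} 32, 48--56.

\bibitem[Saumard and Wellner(2014)]{sw14}
Saumard, A. and Wellner, J.A. (2014). Log-concavity and strong log-concavity: a review. {\it Statist. Surv.} 8, 45--114.

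\bibitem[Shaked and Shanthikumar(2007)]{ss07}
Shaked, M. and Shanthikumar, J.G. (2007). {\it Stochastic Orders}. Springer.

\bibitem[Sudakov and Tsirelson(1978)]{st78}
Sudakov, V.N. and Tsirelson, B.S. (1978). Extremal properties of half-spaces for spherically invariant measures. {\it J. Soviet Math.} 9, 9--18.

\end{thebibliography}

\newpage
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\begin{center}
{\Large SUPPLEMENT}
\end{center}

\section{Proofs}

For a cdf $G$, we set $G(-\infty)=0$ and $G(\infty)=1$. The cdf of a log-concave density and the interpolated cdf of a log-concave pmf are continuous. They are strictly increasing where their values lie in $(0,1)$, because the support is an interval.

\subsection{Proof of Theorem~\ref{thm:lattice}}

The case $m=0$ is trivial. We first take $m=\eps\in\{-1,1\}$ and use induction on $n$.

Let $n=1$. The cases $D=\emptyset$ and $D=\Z$ are clear. If $D=\{k:k\leq r\}$, then $H(r)>H(c)$ gives $r>c$, and so $P(K\in D^{(\eps)})=H(r+\eps)\geq H(c+\eps)$.

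Let $n\geq2$. Put $K'=(K_1,\dots,K_{n-1})$ and $w_j=P(K_n=j)$. Let $G$ be the interpolated cdf of $K_1+\dots+K_{n-1}$, whose pmf is log-concave. Then
$$
H(c)=\sum_jw_jG(c-j),\qquad c\in\R,
$$
since both sides agree at the integers and are linear in between.

The sections $D_j=\{k\in\Z^{n-1}:(k,j)\in D\}$ are decreasing sets, and $D_{j+1}\subset D_j$. Define
$$
y_j=\sup\{y\in\R:\ G(y)<P(K'\in D_j)\}\in[-\infty,\infty].
$$
The sequence $(y_j)$ is non-increasing, and $G(y_j)=P(K'\in D_j)$ by continuity. The induction hypothesis applies at every $y<y_j$. Letting $y\uparrow y_j$ gives
$$
P\left(K'\in D_j^{(\eps)}\right)\geq G(y_j+\eps),
$$
which also holds when $y_j=-\infty$. The section of $D^{(\eps)}$ at $j$ is $D_j^{(\eps)}\cup D_{j-\eps}$. Hence
$$
P(K\in D)=\sum_jw_jG(y_j),\qquad
P\left(K\in D^{(\eps)}\right)\geq\sum_jw_j\max\{G(y_j+\eps),G(y_{j-\eps})\}.
$$
Lemma~\ref{lem:key} below now gives \eqref{main1} for $m=\eps$.

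Next, suppose that \eqref{main1} holds for some $m$ of sign $\eps$. We prove it for $m+\eps$, using $D^{(m+\eps)}=(D^{(m)})^{(\eps)}$. Let $P(K\in D)>H(c)$, and choose $c'>c$ with $P(K\in D)>H(c')$. There are three cases.

If $0<H(c+m)<1$, then $P(K\in D^{(m)})\geq H(c'+m)>H(c+m)$. The one-step inequality applied to $D^{(m)}$ gives the result.

If $H(c+m)=0$ and $\eps=-1$, the required lower bound is zero. If $H(c+m)=0$ and $\eps=1$, then $D\subset D^{(m)}$, so $P(K\in D^{(m)})>0$ and the one-step inequality applies again.

If $H(c+m)=1$, then $\eps=1$ because $H(c)<1$. In this case $P(K\in D^{(m+1)})\geq P(K\in D^{(m)})=1$. $\square$

\subsection{Lemma for Theorem~\ref{thm:lattice}}

\begin{lem}\label{lem:key}
Let $(w_j)$ and $(g_j)$ be log-concave pmfs, and let $G$ be the interpolated cdf of $(g_j)$. Let $(y_j)_{j\in\Z}$ be a non-increasing sequence in $[-\infty,\infty]$, let $c\in\R$ and let $\eps\in\{-1,1\}$. If
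$$
\sum_jw_jG(y_j)>\sum_jw_jG(c-j),
$$
then
$$
\sum_jw_j\max\{G(y_j+\eps),G(y_{j-\eps})\}\geq\sum_jw_jG(c+\eps-j).
$$
\end{lem}

\begin{proof}
Set
$$
e_j=G(y_j)-G(c-j),\qquad e_j'=G(y_j+\eps)-G(c+\eps-j).
$$
Note that $G(y_{j-\eps})-G(c+\eps-j)=e_{j-\eps}$. We are given $\sum_jw_je_j>0$, and we must show that
$$
\Sigma:=\sum_jw_j\max(e_j',e_{j-\eps})\geq0 .
$$
All the series below converge absolutely, since $|e_j|\leq1$ and $|e_j'|\leq1$.

Call $j$ positive if $y_j\geq c-j$, and negative otherwise. Then $e_j,e_j'\geq0$ for positive $j$, and $e_j,e_j'\leq0$ for negative $j$. Split $\Z$ into runs, that is, maximal intervals of indices of the same type. For a run $R$, finite or not, let
$$
M(R)=\sum_{j\in R}w_j|e_j|,\qquad
U(R)=\sum_{j\in R}w_j|e_j'|,\qquad
V(R)=\sum_{j\in R}w_{j+\eps}|e_j| .
$$
These are the mass of the piece between $(y_j)$ and the diagonal line over $R$, and its masses after a shift in each of the two directions. Define
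\begin{align*}
M^+&=\sum_{R\ {\rm positive}}M(R), & W^+&=\sum_{R\ {\rm positive}}\max\{U(R),V(R)\},\\
M^-&=\sum_{R\ {\rm negative}}M(R), & W^-&=\sum_{R\ {\rm negative}}\min\{U(R),V(R)\}.
\end{align*}
The assumption says that $M^+>M^-\geq0$.

\medskip\noindent{\it Step 1: $\Sigma\geq W^+-W^-$.}
Let $\theta_j\in\{0,1\}$ be constant on each run. We claim that
\begin{equation}\label{select}
\max(e_j',e_{j-\eps})\geq\theta_je_j'+(1-\theta_{j-\eps})e_{j-\eps},\qquad j\in\Z .
\end{equation}
If $j$ and $j-\eps$ are in the same run, the right-hand side is one of the two numbers $e_j'$ and $e_{j-\eps}$. Otherwise one of these numbers is non-negative and the other is non-positive, and the right-hand side is at most the non-negative one. This proves \eqref{select}. Multiplying by $w_j$ and summing, we obtain
$$
\Sigma\geq\sum_j\theta_jw_je_j'+\sum_j(1-\theta_j)w_{j+\eps}e_j .
$$
A run $R$ contributes $\pm U(R)$ to the right-hand side if $\theta=1$ on $R$, and $\pm V(R)$ if $\theta=0$ on $R$, the sign being that of the run. Choosing the better value of $\theta$ on each run completes the step.

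\medskip\noindent{\it Step 2: comparison of two runs.}
Let the run $R_1$ lie to the left of the run $R_2$. We have
\begin{equation}\label{Vsign}
V(R_1)M(R_2)-M(R_1)V(R_2)=\sum_{i\in R_1}\sum_{j\in R_2}|e_i||e_j|\,(w_{i+\eps}w_j-w_iw_{j+\eps}).
\end{equation}
By \eqref{lc}, this is non-negative if $\eps=1$ and non-positive if $\eps=-1$. Similarly,
\begin{equation}\label{Usign}
U(R_1)M(R_2)-M(R_1)U(R_2)=\sum_{i\in R_1}\sum_{j\in R_2}w_iw_j\,\left(|e_i'||e_j|-|e_i||e_j'|\right).
\end{equation}
The cdf $G$ has the density $\gamma(y)=g_{\lceil y\rceil}$. Let $I_j$ be the interval with endpoints $c-j$ and $y_j$. Then
$$
|e_i'||e_j|-|e_i||e_j'|=\int_{I_i}\int_{I_j}\kappa(y,z)\,dz\,dy,\qquad
\kappa(y,z)=\gamma(y+\eps)\gamma(z)-\gamma(y)\gamma(z+\eps).
$$
The kernel $\kappa$ is antisymmetric, so its integral over $(I_i\cap I_j)^2$ is zero. For $i<j$, the lower and upper endpoints of $I_i$ are at least those of $I_j$, because $(c-j)$ and $(y_j)$ are both non-increasing. Consequently, if $y\in I_i$, $z\in I_j$ and $y<z$, then both $y$ and $z$ belong to $I_i\cap I_j$. On the rest of $I_i\times I_j$ we thus have $y\geq z$, and \eqref{lc} for $(g_j)$ gives $\eps\kappa(y,z)\leq0$. It follows that \eqref{Usign} is non-positive if $\eps=1$ and non-negative if $\eps=-1$.

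So one of \eqref{Vsign} and \eqref{Usign} is non-negative and the other is non-positive. Hence, for two distinct runs $R$ and $R'$ in either order, at least one of the inequalities
$$
U(R)M(R')\geq U(R')M(R),\qquad V(R)M(R')\geq V(R')M(R)
$$
holds. Either of them implies
\begin{equation}\label{pair}
\max\{U(R),V(R)\}\,M(R')\geq\min\{U(R'),V(R')\}\,M(R).
\end{equation}

\medskip\noindent{\it Step 3: conclusion.}
Summing \eqref{pair} over all positive runs $R$ and all negative runs $R'$ gives $W^+M^-\geq W^-M^+$. Since $M^+>M^-\geq0$, we get $W^-\leq W^+M^-/M^+\leq W^+$. By Step 1, $\Sigma\geq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cont}}

We may assume that $t\neq0$ and, after replacing $A$ by its interior, that $A$ is open. Let $\eps$ be the sign of $t$. For an integer $N\geq1$, put
$$
\delta=|t|/N,\qquad K_i=\lceil Y_i/\delta\rceil,\qquad D=\{k\in\Z^n:\delta k\in A\},\qquad r=\lfloor c/\delta\rfloor .
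$$
The function $x\mapsto P(x-\delta<Y_i\leq x)$ is log-concave, as the convolution of a log-concave density with the indicator of an interval. Hence $K_i$ has a log-concave pmf. Moreover, $D$ is decreasing and $Y_i\leq\delta K_i<Y_i+\delta$.

Since $A$ is open and $\delta K\to Y$ as $N\to\infty$, Fatou's lemma gives $\liminf_NP(K\in D)\geq P(Y\in A)$. For large $N$, we therefore have
$$
P(K\in D)>H(c)\geq P\Big(\sum_iK_i\leq r\Big).
$$
The set $A+t\Delta_n$ is decreasing and contains $\delta D^{(\eps N)}$. Using $Y\leq\delta K$ and then Theorem~\ref{thm:lattice}, we obtain
$$
P(Y\in A+t\Delta_n)\geq P\left(K\in D^{(\eps N)}\right)\geq P\Big(\sum_iK_i\leq r+\eps N\Big)\geq H\big(c+t-(n+1)\delta\big).
$$
It remains to let $N\to\infty$. $\square$

\subsection{Proof of Proposition~\ref{prop:nec}}

For $A=\{y:y_1<z\}$ and $t>0$, we have $A+t\Delta_2=\{y:y_1<z+t\}$. By Lemma~\ref{lem:disp} below, the assumption gives $Y_1\disp Y_1+\sqrt\tau Z$. If $Q$ and $Q_\tau$ are the quantile functions of these two variables, $Q_\tau-Q$ is therefore non-decreasing.

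Let $F$ be the cdf of $Y_1$ and fix $u\in(0,1)$. As $\tau\to0$, we have $Q_\tau(u)\to Q(u)$. Taylor's formula and dominated convergence give
$$
u=EF\left(Q_\tau(u)-\sqrt\tau Z\right)=F(Q_\tau(u))+\frac\tau2f'(Q(u))+o(\tau).
$$
Since $u=F(Q(u))$, it follows that
$$
\frac{Q_\tau(u)-Q(u)}{\tau}\to-\frac{f'(Q(u))}{2f(Q(u))}.
$$
The limit is non-decreasing in $u$, so $f'/f$ is non-increasing. $\square$

\subsection{Proof of Theorem~\ref{thm:tensor}}

i) As convolution preserves log-concavity, it suffices by induction to take $n=2$. Let $A$ be a Borel set with $\mu(A)>H(c)$, and let $t>0$. For $x\in E_1$, denote the section at $x$ by a subscript, and set
$$
\alpha(x)=\mu_2(A_x),\qquad\beta(x)=\mu_2\left((A^t)_x\right).
$$
Consider the subsets of $\R^2$
$$
L=\{(u,v):F_1(u)<\mu_1(\alpha>F_2(v))\},\qquad
L'=\{(u,v):F_1(u)\leq\mu_1(\beta\geq F_2(v))\}.
$$
The function $v\mapsto\mu_1(\alpha>F_2(v))$ is non-increasing and lower semicontinuous, so $L$ is decreasing and open. Let $Y_1$ and $Y_2$ be independent with cdfs $F_1$ and $F_2$. Then $F_1(Y_1)$ and $F_2(Y_2)$ are independent and uniform, and Fubini's theorem gives
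$$
P(Y\in L)=\int\alpha\,d\mu_1=\mu(A),\qquad P(Y\in L')=\int\beta\,d\mu_1=\mu(A^t).
$$
By Theorem~\ref{thm:cont}, it is enough to show that $L+t\Delta_2\subset L'$.

Because $L$ is open, every point of $L+t\Delta_2$ can be written as $(u+r,v+s)$ with $(u,v)\in L$, $r>0$, $s>0$ and $r+s=t$. Let $B=\{\alpha>F_2(v)\}$. Then $\mu_1(B)>F_1(u)$, and \eqref{iso} in $E_1$ gives $\mu_1(B^r)\geq F_1(u+r)$. For $x'\in B^r$, choose $x\in B$ with $d_1(x,x')<r$. Then $(A_x)^s\subset(A^t)_{x'}$ and $\mu_2(A_x)>F_2(v)$, so \eqref{iso} in $E_2$ gives $\beta(x')\geq F_2(v+s)$. Thus
$$
\mu_1\left(\beta\geq F_2(v+s)\right)\geq\mu_1(B^r)\geq F_1(u+r),
$$
which means that $(u+r,v+s)\in L'$.

ii) The function $h(x)=\sum_ih_i(x_i)$ is $1$-Lipschitz on the $\ell^1$ product and has cdf $H$. Hence $\mu(C)=H(c)$ and $\mu(C^t)\leq H(c+t)$. If $\mu(A)\geq H(c)$, then $\mu(A)>H(c')$ for all $c'<c$. Part i) and the continuity of $H$ give $\mu(A^t)\geq H(c+t)$. This applies in particular to $A=C$. $\square$

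\subsection{Proof of Theorem~\ref{thm:func}}

For $\eta>0$, the function $\varphi(y)+\eta\sum_iy_i$ satisfies the same assumptions with the coefficients increased by $\eta$. Since $\disp$ passes to the limit $\eta\to0$, we may assume that the coefficients are positive. After rescaling the $Y_i$, we may assume that they all equal one.

Let $H$ be the cdf of $\sum_iY_i$. Fix $z$ and $c$ such that $B=\{y\in J:\varphi(y)<z\}$ satisfies $P(Y\in B)>H(c)$. By Lemma~\ref{lem:disp} below, it suffices to prove that
\begin{equation}\label{goal}
P\{\varphi(Y)<z+t\}\geq H(c+t)
\end{equation}
for $t<0$ in part i), and for $t>0$ in parts ii) and iii).

For the first two parts, let $A=\{x\in\R^n:x\leq y\mbox{ for some }y\in B\}$. This set is decreasing and contains $B$, so $P(Y\in A+t\Delta_n)\geq H(c+t)$ by Theorem~\ref{thm:cont}. Take $x\in J\cap(A+t\Delta_n)$. There are $y\in B$ and $v\in\Delta_n$ such that $x\leq y+tv$.

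In part i), $t<0$. Then $x\leq y$ and $\sum_i(y_i-x_i)\geq|t|$, so $\varphi(x)\leq\varphi(y)+t<z+t$.

In part ii), $t>0$. The coordinatewise maximum $x\vee y$ belongs to $J$ and lies between $y$ and $y+tv$. Hence $\varphi(x)\leq\varphi(x\vee y)\leq\varphi(y)+t<z+t$.

In both cases \eqref{goal} follows, because $Y\in J$ almost surely.

In part iii), Example~\ref{ex:line} and Theorem~\ref{thm:tensor} give $P(Y\in B^t)\geq H(c+t)$ for the $\ell^1$ distance. Since $\varphi<z+t$ on $J\cap B^t$, \eqref{goal} holds again. $\square$

\subsection{Lemma for Theorem~\ref{thm:func}}

\begin{lem}\label{lem:disp}
Let $S$ have a continuous cdf $H$ that is strictly increasing on $\{0<H<1\}$, and let $X$ be a real random variable. Consider the implication
$$
P(X<z)>H(c)\quad\Rightarrow\quad P(X<z+t)\geq H(c+t).
$$
If it holds for all $z,c$ and all $t>0$, then $X\disp S$. If it holds for all $z,c$ and all $t<0$, then $S\disp X$.
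\end{lem}

\begin{proof}
Take $u,u'\in(0,1)$, with $u<u'$ in the first case and $u>u'$ in the second. Put $s=Q_S(u')-Q_S(u)$ and let $0<\eta<|s|$. With $z=Q_X(u)+\eta$ and $c=Q_S(u)-\eta$, we have $P(X<z)\geq u>H(c)$. The number $t=s+\eta$ has the required sign and $H(c+t)=u'$. The implication thus gives $Q_X(u')\leq z+t=Q_X(u)+s+2\eta$. Letting $\eta\to0$, we obtain
$$
Q_X(u')-Q_X(u)\leq Q_S(u')-Q_S(u).
$$
By \eqref{dispdef}, this is the conclusion in both cases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sum}}

Take the $Y_i$ independent, with cdfs $F_i$. On $J_i$, define $\phi_i=Q_{X_i}\circ F_i$ and $\psi_i=Q_{Z_i}\circ F_i$. Then $\phi_i(Y_i)$ is distributed as $X_i$, and $\psi_i(Y_i)$ as $Z_i$. For $y\leq y'$ in $J_i$, \eqref{dispdef} gives
$$
0\leq\phi_i(y')-\phi_i(y)\leq y'-y\leq\psi_i(y')-\psi_i(y).
$$
Parts ii) and i) of Theorem~\ref{thm:func} then yield
$$
\sum_i\phi_i(Y_i)\ \disp\ \sum_iY_i\ \disp\ \sum_i\psi_i(Y_i).\qquad\square
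$$

\subsection{Proof of Proposition~\ref{prop:ar}}

View $X_t$, $X^a_t$ and $X^b_t$ as functions of the innovation vector $y\in\R^n$. The last two are linear with non-negative coefficients. For $y\leq y'$, induction on $t$ shows that
$$
0\leq X^a_t(y'-y)\leq X_t(y')-X_t(y)\leq X^b_t(y'-y).
$$
Indeed, these inequalities at earlier times show that the lagged values are ordered, so that \eqref{slopes} applies. Summing over $t$, we see that $\varphi=\sum_tX_t$ satisfies the assumptions of parts i) and ii) of Theorem~\ref{thm:func}, with the coefficients of $\sum_tX^a_t$ and $\sum_tX^b_t$ respectively.

Under the alternative assumption, the same induction gives $|X_t(y')-X_t(y)|\leq X^b_t(|y'-y|)$ for all $y,y'$, where the absolute value of a vector is taken coordinatewise. Part iii) of Theorem~\ref{thm:func} then applies. $\square$

\end{document}
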